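\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newenvironment{proclaim}[1]{\par\bigskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Boundaries of $\Out(F_N)$ and\\ the stabilization of length functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every nonelementary probability measure on $\Out(F_N)$, with no moment condition, almost every path of the random walk converges in compactified Outer space to a uniquely ergodic tree. This settles a question of Horbez, which had been answered for measures with a finite first moment. The convergence is always exponentially fast. For a fixed finite support, the Lyapunov exponent is a real analytic function of the transition probabilities.
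\end{abstract}

\section*{Introduction}

\subsection{Random automorphisms and their limits}

Take two nontrivial words in a free group $F=F_N$, $N\ge3$. Apply a random automorphism to both, then an independent one, and so on. Does the ratio of their cyclically reduced lengths stabilize? In geometric terms, does the random walk on $\Out(F)$ converge to a point on the boundary of the Culler--Vogtmann Outer space?

For mapping class groups the corresponding problem was solved by Kaimanovich and Masur~\cite{KM}. Almost every (a.e.) path of a nonelementary random walk converges in the Thurston compactification, and the limit foliation is uniquely ergodic. No moment condition is needed.

For $\Out(F)$, Horbez~\cite{H1} proved that a.e.\ path accumulates on a single \emph{simplex} of free arational trees. The trees in such a simplex have the same dual lamination but different metrics. He asked whether the simplex is almost surely (a.s.) a point, and noted that the argument of~\cite{KM} rests on a criterion of Masur for which he knew no good analogue; see \cite[Section~2]{H1}. Namazi, Pettet and Reynolds \cite[Theorem~7.14]{NPR} gave a positive answer for measures with a \emph{finite first moment}, and the result is used under that assumption in \cite[Theorem~2.1]{KMPT}. Their proof follows a folding path tracked by the random walk. The methods of~\cite{MT,Ch} work without moments, but they control distances up to bounded errors and do not separate the points of a simplex.

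Here we remove the moment assumption by an idea from the work of Vershik and Malyutin on braid groups~\cite{VM}. They find a \emph{finite} collection $K$ such that, whatever the element $g$ may be, some element of $gK$ is strongly contracting. The contracting elements then form a \emph{cofinite} set: finitely many right translates of it cover the group. The walk visits such a set infinitely often, however long its jumps are.

\subsection{Statement of results}

Write $\ell(u)$ for the cyclically reduced length of $u\in F$. Let $\TT$ be compactified Outer space, and let $\CC$ be the space of projective currents. The intersection form is denoted by $\ip T\eta$ (see Section~1).

A probability measure $\mu$ on $G=\Out(F)$ is \emph{nonelementary} if the group generated by its support is not virtually cyclic and does not virtually preserve the conjugacy class of a nontrivial finitely generated subgroup of infinite index in $F$. This is the class of measures considered in~\cite{H1}. It contains every measure whose support generates $G$. We write $\omega=(g_1,g_2,\dots)$ for a sequence of independent $\mu$-distributed elements, and $w_n=g_1\cdots g_n$.

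\paragraph{Two $\mu$-boundaries.}

\begin{proclaim}{Theorem 1}
Let $\mu$ be nonelementary. Then $\TT$ and $\CC$ carry unique $\mu$-stationary measures $\nu$ and $\nu^*$, and these have no atoms. For a.e.\ $\omega$, the measures $w_n\nu$ and $w_n\nu^*$ converge to point measures, at points $T_\omega\in\TT$ and $\eta_\omega\in\CC$.
\end{proclaim}

\paragraph{Convergence of paths and unique ergodicity.}

\begin{proclaim}{Theorem 2}
Let $\mu$ be nonelementary. For a.e.\ $\omega$ we have $w_nT\to T_\omega$ for every point $T$ of Outer space, and $F$ acts freely on $T_\omega$. Moreover, for $T\in\TT$ and $\eta\in\CC$,
$$\ip{T}{\eta_\omega}=0\iff T=T_\omega,\qquad \ip{T_\omega}{\eta}=0\iff\eta=\eta_\omega.$$
\end{proclaim}

By \cite[Theorem~1.1]{KL2}, $\ip T\eta=0$ if and only if $\eta$ is supported on the dual lamination of $T$. So the first equivalence shows that the limit simplex is a point, which answers Horbez's question. The second shows that the dual lamination carries only one projective current.

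\paragraph{The speed of stabilization.}
Put
$$\Lambda(g)=\sup_{u\ne1}\frac{\ell(g^{-1}u)}{\ell(u)}.$$
We identify a tree with its translation length function, and scale $T_\omega$ so that $\sup T_\omega(u)/\ell(u)=1$.

\begin{proclaim}{Theorem 3}
For every nonelementary $\mu$ there is $c>0$ such that a.s., for all sufficiently large $n$,
$$\left|\frac{\ell(w_n^{-1}u)}{\Lambda(w_n)}-T_\omega(u)\right|\le e^{-cn}\,\ell(u)\qquad\text{for all }u\in F.$$
\end{proclaim}

In particular, for nontrivial $u,v$ the ratio $\ell(w_n^{-1}u)/\ell(w_n^{-1}v)$ tends exponentially fast to a finite positive limit. We know of no earlier rate, even for finitely supported measures.

\subsection{Consequences for growth rates}

For finitely supported $\mu$, let $\lambda(\mu)=\lim\frac1n\log\Lambda(w_n)$ be the Lyapunov exponent. It is the rate of escape in the Lipschitz metric on Outer space.

\begin{proclaim}{Theorem 4}
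Let a finite set $S\subset G$ be the support of a nonelementary measure. Then $\lambda$ is real analytic on the open simplex of probability measures with support $S$.
\end{proclaim}

This is the counterpart of theorems of Peres~\cite{Pe} for matrices and of Gou\"ezel~\cite{Go} for hyperbolic groups. One of our lemmas also gives a multiplicative ergodic theorem that needs neither independence nor irreducibility.

\begin{proclaim}{Theorem 5}
Let $(g_n)$ be a stationary ergodic sequence in $G$ with $\EE\log\Lambda(g_1)<\infty$. Then a.s.\ the limit $\lim\frac1n\log\ell(w_n^{-1}u)$ exists for every $u\ne1$. The limits lie in a nonrandom set that has no accumulation point other than, possibly, $0$.
\end{proclaim}

For independent increments, Horbez~\cite{H2} proved that these limits exist and take finitely many values.

\subsection{The method and its sources}

In~\cite{VM}, the uniformity in $g$ comes from a normal free subgroup. Here it comes from linearity. We place trees and currents in normed spaces on which the norm of every $g\in G$ is almost attained at one of two fixed points. This yields a contracting collection of two elements. It resembles the finite sets of Abels, Margulis and Soifer~\cite{AMS} in linear groups.

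The normed space is modelled on quasimorphisms, on which the action of $\Out(F)$ was studied in~\cite{HS}. The approximation in Lemma~3.2 is close to the one behind the intersection form~\cite{KL1}, and Lemma~3.3 is an inequality of Doeblin--Fortet type. Section~8 uses the arguments of Le Page~\cite{LP} and Peres~\cite{Pe}. We do not discuss the maximality of the boundaries.

\section{Trees and currents. Definitions}

\paragraph{1.1. Trees.}
Fix a basis of $F$, and let $|u|$ be the word length. For a conjugation-invariant function $q$ on $F$ with $q(1)=0$, put
$$|q|_0=\sup_{u\ne1}\frac{|q(u)|}{\ell(u)},\qquad (gq)(u)=q(g^{-1}u).$$
Outer space is the set of projective classes of length functions of free minimal simplicial metric $F$-trees. Its closure $\TT$ under pointwise convergence is compact. The Cayley tree is $T_0=\ell$. We have
$$\Lambda(g)=|gT_0|_0\ge1,\qquad |gq|_0\le\Lambda(g)|q|_0 .$$
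The length function of a point of Outer space is bounded below by a positive multiple of $T_0$.

\paragraph{1.2. Currents.}
A \emph{current} is a nonzero $F$-invariant, flip-invariant Radon measure on the set of pairs of distinct points of $\partial F$; see~\cite{Ka}. It is determined by the masses $\eta(v)$ of the cylinders of nontrivial reduced words $v$. Currents converge if and only if all these masses do. The projective space $\CC$ is compact, and $G$ acts on it by homeomorphisms.

For $u\ne1$, let $n_v(u)$ be the number of occurrences of $v$ per period in the periodic reduced word of $u$. The \emph{counting current} $\eta_u$ is given by $\eta_u(v)=n_v(u)+n_v(u^{-1})$. We have $g\eta_u=\eta_{gu}$, and the multiples of counting currents are dense.

By~\cite{KL1}, there is a jointly continuous, $G$-invariant form $\ip T\eta\ge0$ on trees and currents, homogeneous in each variable, with $\ip T{\eta_u}=T(u)$. Put $|\eta|=\ip{T_0}\eta>0$. Then
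$$|T|_0=\max_{|\eta|=1}\ip T\eta,\qquad \Lambda(g)=\max_{|\eta|=1}|g^{-1}\eta|.$$
The \emph{angle}
$$\alpha(T,\eta)=\frac{\ip T\eta}{|T|_0\,|\eta|}\in[0,1]$$
is a continuous function on $\TT\times\CC$. We call $T$ and $\eta$ \emph{orthogonal} if it vanishes.

We represent points of $\TT$ and $\CC$ by trees with $|T|_0=1$ and currents with $|\eta|=1$. Inside a norm or the form, $gT$ and $g\eta$ denote the unnormalized images. By joint continuity and compactness, the metric $d(T,T')=|T-T'|_0$ induces the topology of $\TT$.

\paragraph{1.3. Hyperbolic elements.}
We call $\varphi\in G$ \emph{hyperbolic} if it is fully irreducible and atoroidal. That is, no nonzero power of $\varphi$ preserves the conjugacy class of a proper free factor or of a nontrivial element. We use two known properties of such elements.

\begin{itemize}
\item[(A)] The element $\varphi$ has exactly two fixed points $T^\pm_\varphi$ in $\TT$ and two fixed points $\eta^\pm_\varphi$ in $\CC$. In each space, $\varphi^m$ converges as $m\to+\infty$ to the attracting ($+$) point, uniformly on compact sets missing the repelling ($-$) point. For $\TT$ see~\cite{LL}. For $\CC$ this is a theorem of R.~Martin; see~\cite{Uy}.
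\item[(B)] For each sign, $\eta^\pm_\varphi$ is the only point of $\CC$ orthogonal to $T^\pm_\varphi$, and $T^\pm_\varphi$ is the only point of $\TT$ orthogonal to $\eta^\pm_\varphi$ \cite[Theorem~1.3]{KL2}.
\end{itemize}

Two hyperbolic elements are \emph{independent} if they have no common fixed point in $\TT$. By (B), they then have none in $\CC$.

\section{Random walks. Definitions and a lemma}

\paragraph{2.1. Stationary measures.}
Let $\PP$ be the law of $\omega$, let $\theta$ be the shift, and put $w_{j,n}=g_{j+1}\cdots g_n$. The reflected measure $\check\mu(g)=\mu(g^{-1})$ is nonelementary whenever $\mu$ is.

A probability measure $\nu$ on a compact metric $G$-space is \emph{stationary} if $\nu=\sum\mu(g)\,g\nu$. Such measures exist. For each of them, $w_n\nu$ converges a.s., and the mean of the limit is $\nu$~\cite{Fu}.

The next lemma passes from the group generated by the support of $\mu$ to the semigroup $\Gamma$ generated by it.

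\begin{proclaim}{2.2. Lemma}
If $\mu$ is nonelementary, then $\Gamma$ contains two independent hyperbolic elements.
\end{proclaim}

\begin{proof}
By \cite{H1}, a.e.\ path converges in the free factor graph to a boundary point that is a class of free arational trees, and the law of this point has no atoms. By~\cite{DT}, the co-surface graph $Y$ is Gromov hyperbolic and its loxodromic isometries in $G$ are exactly the hyperbolic elements. Moreover, $\partial Y$ is the set of classes of free arational trees, and the natural map from the free factor graph to $Y$ extends continuously to these classes.

Fix $o\in Y$. Then $w_no$ converges a.s.\ to a point of $\partial Y$, whose law $\pi$ has no atoms. Let $\check\pi$ be the corresponding law for $\check\mu$. Put $m=\lfloor n/2\rfloor$. In probability, $w_no$ is asymptotically close to $w_mo$, and $w_n^{-1}o$ to $w_{m,n}^{-1}o$. Since $w_m$ and $w_{m,n}$ are independent, $(w_no,w_n^{-1}o)$ converges in law to $\pi\times\check\pi$.

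So for every $(\xi,\xi')$ in the support of $\pi\times\check\pi$ there are $h_k\in\Gamma$ with $h_ko\to\xi$ and $h_k^{-1}o\to\xi'$. If $\xi\ne\xi'$, then $h_k$ is eventually loxodromic, and its fixed points tend to $\xi$ and $\xi'$. Two such pairs with four distinct coordinates give hyperbolic elements with no common fixed point in $\partial Y$. Their fixed trees are free and arational, so these elements are independent.
\end{proof}

In Sections 4--8, $\mu$ is nonelementary and $\varphi_1,\varphi_2\in\Gamma$ are such elements.

\section{Almost additive functions. Lemmas}

\paragraph{3.1. The space $\QQ$.}
For $f\colon F\to\mathbb R$, put
$$\df f=\sup\{|f(uv)-f(u)-f(v)|:\ |uv|=|u|+|v|\}.$$
Suppose $\df f<\infty$. For a cyclically reduced word $c$, the sequence $f(c^n)$ is additive up to $\df f$. Hence $\bar f(c)=\lim f(c^n)/n$ exists and $|\bar f(c)-f(c)|\le\df f$. Adding a fixed prefix and suffix does not change this limit. So $\bar f(u)=\lim f(u^n)/n$ exists for all $u$ and is conjugation-invariant. Cutting a word into letters shows that $|\bar f|_0<\infty$.

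Let $\QQ$ be the vector space of those functions $q=\bar f$ that satisfy $q(u^{-1})=q(u)$. Put
$$D(q)=\inf\{\df f:\bar f=q\},\qquad \|q\|=|q|_0+D(q).$$
Taking for $f$ the word length, we see that $T_0\in\QQ$ and $\|T_0\|=1$. Taking for $f$ the number of occurrences of $v^{\pm1}$, we see that $u\mapsto\eta_u(v)$ lies in $\QQ$.

For each reduced word $v\ne1$, fix a letter $s_v$ such that the word $vs_v$ is cyclically reduced, and put $q_v=q(vs_v)-q(s_v)$. If $q=\bar f$, then
$$|f(v)-q_v|\le3\df f,\qquad |f(v)|\le(|v|+2)|q|_0+3\df f.\eqno(3.1)$$
The second inequality also holds for $v=1$.

\begin{proclaim}{3.2. Lemma}
Each $q\in\QQ$ has a unique continuous homogeneous extension $\ip q\eta$ to currents with $\ip q{\eta_u}=q(u)$. For every $L\ge1$,
$$\Big|\ip q\eta-\frac1{2L}\sum_{|v|=L}q_v\,\eta(v)\Big|\le\frac{4D(q)}{L}\,|\eta|.\eqno(3.2)$$
\end{proclaim}

\begin{proof}
Let $q=\bar f$, and let $c$ be cyclically reduced of length $m$. For $0\le j<L$, let $c_j$ be the cyclic shift of $c$ by $j$ letters. Cut $c_j^L$ into $m$ blocks of length $L$. By (3.1), the sum of $q_v$ over these blocks differs from $q(c_j^L)=Lq(c)$ by at most $4m\df f$.

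As $j$ varies, each position modulo $m$ starts exactly $L$ blocks. Summing over $j$ and dividing by $L^2$, we get
$$\Big|q(c)-\frac1L\sum_{|v|=L}q_v\,n_v(c)\Big|\le\frac{4m\df f}{L}.$$
Averaging this with the same inequality for $c^{-1}$ gives (3.2) for counting currents. By density, the sums in (3.2) form a uniformly Cauchy sequence of continuous functions on $\{|\eta|=1\}$. Their limit is the required extension.
\end{proof}

By density, $\ip{gq}{g\eta}=\ip q\eta$ whenever $gq\in\QQ$, and $|q|_0=\max_{|\eta|=1}|\ip q\eta|$. So a current is an element of the dual space $\QQ^*$, with $\|\eta\|_*=|\eta|$.

We equip $\CC$ with $d(\eta,\eta')=\|\eta-\eta'\|_*$. This is a metric, since the functions $\eta(v)$ come from $\QQ$. It is continuous by (3.2) and the bound $|q_v|\le(L+2)\|q\|$. Hence it induces the topology of the compact space $\CC$.

In the next lemma it is essential that the constant $9$ does not depend on $g$. Put $C=4N+5$.

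\begin{proclaim}{3.3. Lemma}
The space $\QQ$ is $G$-invariant, and for all $g\in G$ and $q\in\QQ$,
$$\|gq\|\le9\|q\|+C\Lambda(g)|q|_0,\qquad \|gq\|\le C\Lambda(g)\|q\|.\eqno(3.3)$$
For each $R$, only finitely many $g$ satisfy $\Lambda(g)\le R$.
\end{proclaim}

\begin{proof}
Put $\Lambda=\Lambda(g)$, and let $\Phi$ be an automorphism representing $g^{-1}$. For a basis element $s$, consider the vertices of the Cayley tree that $\Phi(s)$ moves by at most $2\Lambda$. They span a subtree containing the axis of $\Phi(s)$.

Any two of these subtrees meet. This is clear if the axes of $\Phi(s)$ and $\Phi(t)$ meet. If the axes are at distance $r>0$, then
$$\ell(\Phi(s))+\ell(\Phi(t))+2r=\ell(\Phi(st))\le2\Lambda,$$
so the vertex of one axis nearest to the other lies in both subtrees. By Helly's property, all the subtrees share a vertex. After conjugating, we may therefore assume that $|\Phi(s)|\le2\Lambda$ for every $s$. This proves the last assertion.

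Let $|uv|=|u|+|v|$. Write $\Phi(u)=u'c$ and $\Phi(v)=c^{-1}v'$, where these products and $u'v'$ are reduced. The bounded cancellation lemma, in the form of \cite[Lemma~3.1]{BFH}, gives
$$|c|\le\sum_s|\Phi(s)|\le2N\Lambda.$$
(Indeed, $\Phi$ is a composition of at most $\sum_s|\Phi(s)|$ Stallings folds, each with cancellation constant at most $1$.)

If $q=\bar f$, then $gq=\overline{f\circ\Phi}$. By (3.1),
$$|f(u'v')-f(u'c)-f(c^{-1}v')|\le3\df f+|f(c)|+|f(c^{-1})|\le9\df f+(4N\Lambda+4)|q|_0 .$$
Hence $\|gq\|\le9D(q)+C\Lambda|q|_0$, which implies both inequalities.
\end{proof}

\section{A universally contracting pair}

Let $M$ be either $\TT$ or $\CC$, and let $x_i^\pm\in M$ be the fixed points of $\varphi_i$.

\begin{proclaim}{4.1. Lemma}
There is a constant $K$ such that for every $g\in G$ there is $i\in\{1,2\}$ with
$$d(gx,gx_i^+)\le K\,d(x,x_i^+)\qquad\text{for all }x\in M.$$
\end{proclaim}

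\begin{proof}
Write $T_i=T^+_{\varphi_i}$ and $\eta_i=\eta^+_{\varphi_i}$. By (B), no current is orthogonal to both $T_i$, and no tree to both $\eta_i$. By compactness there is $b>0$ such that, for all $\eta$ and $T$,
$$\max_i\ip{T_i}\eta\ge b|\eta|,\qquad \max_i\ip T{\eta_i}\ge b|T|_0.$$

Let $M=\TT$. Choose $\eta$ with $|\eta|=1$ and $|g^{-1}\eta|=\Lambda(g)$. For some $i$,
$$|gT_i|_0\ge\ip{T_i}{g^{-1}\eta}\ge b\Lambda(g).$$
The operator norm of $g$ with respect to $|\cdot|_0$ is at most $\Lambda(g)$.

Let $M=\CC$. For some $i$,
$$\|g\eta_i\|_*=\ip{g^{-1}T_0}{\eta_i}\ge b\Lambda(g^{-1}).$$
By (3.3), the operator norm of $g$ on $\QQ^*$ is at most $C\Lambda(g^{-1})$.

In any normed space, the normalizations of nonzero vectors $y$ and $z$ are at distance at most $2\|y-z\|/\|z\|$. So $K=2C/b$ works in both cases.
\end{proof}

For a compact set $Z\subset M\smallsetminus\{x_1^-,x_2^-\}$ and $\eps>0$, put
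$$H(Z,\eps)=\{h\in G:\ \diam hZ\le\eps\}.$$

\begin{proclaim}{4.2. Proposition}
There is $m\ge1$ such that for every $g\in G$ one of $g\varphi_1^m$, $g\varphi_2^m$ lies in $H(Z,\eps)$. Consequently, there are $r\ge1$ and $p>0$ such that for every $g\in G$ there is $k\in\{1,\dots,r\}$ with
$$\PP\big(gw_k\in H(Z,\eps)\big)\ge p.\eqno(4.1)$$
\end{proclaim}

\begin{proof}
By (A), we can choose $m$ so that $\varphi_i^mZ$ lies within $\eps/2K$ of $x_i^+$ for both $i$. Now apply Lemma~4.1. Inequality (4.1) follows because $\varphi_1^m,\varphi_2^m\in\Gamma$.
\end{proof}

\section{Proof of Theorem 1}

With Proposition~4.2 in hand, we can follow \cite[Lemma~3.3 and Proposition~4.4]{VM}. Let $\nu$ be any stationary measure on $M$.

Suppose that $\nu$ has atoms. By stationarity, the atoms of largest mass form a finite set invariant under $\varphi_1$ and $\varphi_2$. By (A), its points are fixed by both elements, which contradicts independence.

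So for each $\eps>0$ there is a compact set $Z$ missing $x_1^-,x_2^-$ with $\nu(Z)\ge1-\eps$. By (4.1) and the Markov property, a.e.\ path visits $H(Z,\eps)$ infinitely often. At these times, $w_n\nu$ gives mass at least $1-\eps$ to a set of diameter at most $\eps$. By compactness, $\lim w_n\nu$ gives mass at least $1-\eps$ to a closed ball of radius $2\eps$. As $\eps$ is arbitrary, the limit is a.s.\ a point measure.

Apply this to the average of two stationary measures. The two measures then have the same limit along a.e.\ path, and taking means shows that they are equal. \qed

\medskip
By construction, $T_\omega$ and $\eta_\omega$ have laws $\nu$ and $\nu^*$, and
$$T_\omega=w_nT_{\theta^n\omega},\qquad \eta_\omega=w_n\eta_{\theta^n\omega}.\eqno(5.1)$$
Since $\nu$ has no atoms, a.e.\ path visits each element of $G$ only finitely often. By Lemma~3.3,
$$\Lambda(w_n)\to\infty\quad\text{and}\quad\Lambda(w_n^{-1})\to\infty\qquad\text{a.s.}\eqno(5.2)$$

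\section{Proof of Theorem 2}

We first apply the contracting pair to sets instead of measures.

\begin{proclaim}{Claim (1)}
Almost surely, at most one point of $\TT$ is orthogonal to $\eta_\omega$, and at most one point of $\CC$ is orthogonal to $T_\omega$.
\end{proclaim}

\begin{proof}
Let $Z(\omega)\subset M$ be either of these two compact sets of orthogonal points. By (5.1), $Z(\omega)=w_nZ(\theta^n\omega)$. By (B) and the absence of atoms, $Z(\omega)$ a.s.\ misses $x_1^-$ and $x_2^-$. So there is a fixed compact set $Z$ missing these points with $\PP(Z(\omega)\subset Z)\ge1/2$.

Fix $\eps>0$ and condition on $g_1,\dots,g_n$. Take $k$ from (4.1) for $g=w_n$. With probability at least $p$ we have $w_{n+k}\in H(Z,\eps)$. Independently of this, with probability at least $1/2$ we have $Z(\theta^{n+k}\omega)\subset Z$. Therefore
$$\PP\big(\diam Z(\omega)\le\eps\ \big|\ g_1,\dots,g_n\big)\ge p/2\qquad\text{for all }n.$$
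By L\'evy's zero--one law, $\diam Z(\omega)\le\eps$ a.s.
\end{proof}

\begin{proclaim}{Claim (2)}
As $\delta\to0$,
$$\sup_\eta\nu\{T:\alpha(T,\eta)\le\delta\}\to0,\qquad \sup_T\nu^*\{\eta:\alpha(T,\eta)\le\delta\}\to0 .$$
\end{proclaim}

\begin{proof}
The two statements have the same proof, so we consider the first. Let $\eta^\perp$ be the closed set of trees orthogonal to $\eta$. The function $\psi(\eta)=\nu(\eta^\perp)$ is upper semicontinuous, and $\psi(\eta)=\sum\mu(g)\psi(g^{-1}\eta)$.

Let $\eta$ be a maximum point of $\psi$. Then $\psi(g^{-1}\eta)=\psi(\eta)$ for all $g\in\Gamma$. By (B), there is $i$ with $T^+_{\varphi_i}\notin\eta^\perp$. By (A) and the absence of atoms,
$$\psi(\eta)=\psi(\varphi_i^{-m}\eta)=(\varphi_i^m\nu)(\eta^\perp)\to0 .$$
Thus $\psi\equiv0$. The upper semicontinuous functions $\eta\mapsto\nu\{\alpha(\cdot,\eta)\le\delta\}$ decrease to $\psi$, and Dini's theorem makes the convergence uniform.
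\end{proof}

By Claim~(2), fix $\delta>0$ so that both suprema are at most $1/2$. Fix a typical $\omega$. The currents $\eta$ with $\alpha(w_n^{-1}T_0,\eta)>\delta$ have $\nu^*$-measure at least $1/2$. By Theorem~1 we can therefore choose currents $\eta_n$ with
$$|\eta_n|=1,\qquad |w_n\eta_n|\ge\delta\Lambda(w_n^{-1}),\qquad w_n\eta_n\to\eta_\omega\ \text{ in }\CC.$$

Let $S_n$ be any trees with $|S_n|_0=1$ and $\inf|w_nS_n|_0>0$. By invariance of the form and (5.2),
$$\alpha(w_nS_n,w_n\eta_n)\le\frac1{|w_nS_n|_0\,\delta\Lambda(w_n^{-1})}\to0 .$$
So every accumulation point of $w_nS_n$ is orthogonal to $\eta_\omega$. We use this twice.

First, choose $\xi_n$ with $|\xi_n|=1$ and $|w_n^{-1}\xi_n|=\Lambda(w_n)\ge1$. If $|S|_0=1$ and $\alpha(S,w_n^{-1}\xi_n)>\delta$, then $|w_nS|_0\ge\delta$. Such trees $S$ have $\nu$-measure at least $1/2$, so we can choose $S_n$ among them with $w_nS_n\to T_\omega$. Hence $\ip{T_\omega}{\eta_\omega}=0$. Together with Claim~(1), this gives both equivalences of the theorem.

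Second, let $S_n=T$ be a point of Outer space. It dominates a positive multiple of $T_0$, so $\inf|w_nT|_0>0$. Every accumulation point of $w_nT$ is thus orthogonal to $\eta_\omega$, and equals $T_\omega$.

Finally, Claim~(2), applied to the countably many currents $\eta_u$, shows that a.s.\ $T_\omega(u)>0$ for all $u\ne1$. So the action on $T_\omega$ is free. \qed

\section{Proof of Theorem 3}

Let $\sigma(g)$ be the supremum of $|B(gq,gq')|$ over $q,q'$ in the unit ball of $\QQ$ and alternating bilinear forms $B$ on $\QQ$ of norm at most $1$. This is the norm of $g$ on the space of such forms, so $\sigma(gh)\le\sigma(g)\sigma(h)$. Put
$$\kappa(g)=\frac{\sigma(g)}{\Lambda(g)^2}.$$
By (3.3), $\kappa(g)\le C^2$. We show that $\kappa(w_n)$ tends to zero, and then use submultiplicativity to obtain a rate. Put
$$a(\eta,\omega)=\inf_{n\ge0}\alpha(w_nT_0,\eta)=\inf_{n\ge0}\frac{|w_n^{-1}\eta|}{\Lambda(w_n)\,|\eta|},\qquad
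Y_j=\sup_{n\ge j}\frac{\Lambda(w_j)\Lambda(w_{j,n})}{\Lambda(w_n)}.$$

\begin{proclaim}{7.1. Lemma}
As $\delta\to0$, we have $\sup_\eta\PP(a(\eta,\omega)\le\delta)\to0$ and $\sup_j\PP(Y_j\ge1/\delta)\to0$.
\end{proclaim}

\begin{proof}
Fix $\eta$. The numbers $\alpha(w_nT_0,\eta)$ are positive and tend to $\alpha(T_\omega,\eta)$, which is a.s.\ positive by Claim~(2). So $a(\eta,\omega)>0$ a.s. Since $\alpha$ is uniformly continuous, $a$ is continuous in $\eta$. Hence $\PP(a(\eta,\omega)\le\delta)$ is upper semicontinuous in $\eta$, and Dini's theorem gives the first statement.

Given $w_j$, choose $\eta$ with $|\eta|=1$ and $|w_j^{-1}\eta|=\Lambda(w_j)$. For $n\ge j$,
$$\Lambda(w_n)\ge|w_{j,n}^{-1}w_j^{-1}\eta|\ge a(w_j^{-1}\eta,\theta^j\omega)\,\Lambda(w_{j,n})\Lambda(w_j).$$
Since $\theta^j\omega$ is independent of $w_j$, the second statement follows from the first.
\end{proof}

\begin{proclaim}{7.2. Lemma}
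Almost surely, $\kappa(w_n)\to0$.
\end{proclaim}

\begin{proof}
For $g\in G$, put
$$\beta(g)=\frac1{\Lambda(g)}\ \inf_{\zeta\in\CC}\ \sup\{|gq|_0:\ \|q\|\le1,\ \ip q\zeta=0\}.$$

\emph{Step 1: $\beta(w_n)\to0$ in probability.} Let $v_n$ be a typical path of the $\check\mu$-walk. By Theorem~2, $v_nT_0$ converges to a tree orthogonal to exactly one point $\zeta\in\CC$. As $v_n^{-1}$ has the law of $w_n$, it suffices to show that $\beta(v_n^{-1})\to0$.

Suppose not. Then along a subsequence there are $q_n\in\QQ$ and currents $\eta_n$ with
$$\|q_n\|\le1,\quad\ip{q_n}\zeta=0,\quad|\eta_n|=1,\quad|\ip{q_n}{v_n\eta_n}|\ge\eps\Lambda(v_n^{-1}),$$
for some $\eps>0$. Since $|v_n\eta_n|\le\Lambda(v_n^{-1})$, we get $d(v_n\eta_n,\zeta)\ge\eps$ in $\CC$. We also get $|v_n\eta_n|\ge\eps$, so by (5.2)
$$\alpha(v_nT_0,v_n\eta_n)=\frac1{\Lambda(v_n)\,|v_n\eta_n|}\to0 .$$
This forces $v_n\eta_n\to\zeta$ in $\CC$, a contradiction.

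\emph{Step 2: $\kappa(w_{2n})\to0$ in probability.} Let $h,h'\in G$ and $\zeta\in\CC$, and let $q,q'$ lie in the unit ball of $\QQ$. Exchanging $q$ and $q'$ if necessary, we find $|t|\le1$ such that $q''=q'-tq$ satisfies $\ip{q''}\zeta=0$. Note that $\|q''\|\le2$. For an alternating form $B$ of norm at most $1$, (3.3) gives
$$|B(hh'q,hh'q')|=|B(hh'q,hh'q'')|\le C\Lambda(hh')\big(18\,C\Lambda(h')+C\Lambda(h)\,|h'q''|_0\big).$$
Taking the supremum over $B,q,q'$ and then the infimum over $\zeta$, we obtain
$$\kappa(hh')\le2C^2\,\frac{\Lambda(h)\Lambda(h')}{\Lambda(hh')}\Big(\frac9{\Lambda(h)}+\beta(h')\Big).$$
Put $h=w_n$ and $h'=w_{n,2n}$, and apply Lemma~7.1, (5.2) and Step~1.

\emph{Step 3.} By submultiplicativity,
$$\sup_{n\ge j}\kappa(w_n)\le C^2\,Y_j^2\,\kappa(w_j).$$
The right side tends to zero in probability along even $j$. The left side is nonincreasing in $j$, so it tends to zero a.s.
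\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $\check\nu^*$ be the $\check\mu$-stationary measure on $\CC$. The map
$$(\eta,\omega)\mapsto(g_1^{-1}\eta,\theta\omega)$$
preserves $\check\nu^*\times\PP$. It is ergodic because the stationary measure is unique. By Lemmas~7.1 and~7.2, there are $\delta>0$, $r\ge1$ and a set $E$ of measure $e>0$ on which
$$a(\eta,\omega)\ge\delta,\qquad \sigma(w_n)\le\frac12\Big(\frac{|w_n^{-1}\eta|}{|\eta|}\Big)^2\quad\text{for all }n\ge r.$$

Fix a typical pair $(\eta,\omega)$ with $|\eta|=1$, and put $b_n=|w_n^{-1}\eta|$. Let $j_1<j_2<\cdots$ be the times of every $r$-th visit of its orbit to $E$. Then $j_{k+1}-j_k\ge r$, and $j_k/k\to r/e$ by the ergodic theorem. The definition of $E$ gives
$$\sigma(w_{j_k,j_{k+1}})\le\frac12\Big(\frac{b_{j_{k+1}}}{b_{j_k}}\Big)^2,\qquad
\Lambda(w_n)\ge b_n\ge\delta\,b_{j_k}\Lambda(w_{j_k,n})\quad(n\ge j_k).$$
Multiplying the first inequalities, we get $\sigma(w_{j_k})\le A\,2^{-k}b_{j_k}^2$, with $A$ depending only on $(\eta,\omega)$. Hence for $n,m\ge j=j_k$,
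$$C^2\sigma(w_j)\,\frac{\Lambda(w_{j,n})\Lambda(w_{j,m})}{\Lambda(w_n)\Lambda(w_m)}\le\tau_k:=\frac{AC^2}{\delta^2}\,2^{-k}.\eqno(7.1)$$

Put $S_n=w_nT_0/\Lambda(w_n)$. For currents $\xi,\xi'$, consider the alternating form
$$(\xi\wedge\xi')(q,q')=\ip q\xi\ip{q'}{\xi'}-\ip q{\xi'}\ip{q'}\xi .$$
Its norm is at most $2|\xi||\xi'|$. We have $w_nT_0=w_j(w_{j,n}T_0)$ and $\|w_{j,n}T_0\|\le C\Lambda(w_{j,n})$. So (7.1) gives
$$|(\xi\wedge\xi')(S_n,S_m)|\le2\tau_k\qquad\text{whenever }|\xi|=|\xi'|=1 .$$
Choose $\xi'$ with $\ip{S_m}{\xi'}=1$, and put $t=\ip{S_n}{\xi'}\ge0$. Varying $\xi$, we get $|S_n-tS_m|_0\le2\tau_k$. Hence $|1-t|\le2\tau_k$ and $|S_n-S_m|_0\le4\tau_k$.

Letting $m\to\infty$, we obtain $|S_n-T_\omega|_0\le4\tau_k$ for all $n\ge j_k$. This proves the theorem for every $c<(e/r)\log2$.
\end{proof}

Taking $m=n$ in (7.1), we also see that for such $c$
$$\kappa(w_n)\le e^{-cn}\quad\text{for all large }n,\quad\text{a.s.}\eqno(7.2)$$

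\section{The analyticity of the Lyapunov exponent}

In this section $\mu$ has finite support $S$.

\begin{proclaim}{8.1. Lemma (on contraction in the mean)}
There are $A'>0$ and $\gamma\in(0,1)$ such that $\EE\,d(w_n^{-1}\xi,w_n^{-1}\xi')\le A'\gamma^n$ for all $n$ and all $\xi,\xi'\in\CC$.
\end{proclaim}

\begin{proof}
Put $\rho(\xi,\xi')=\|\xi\wedge\xi'\|/(|\xi||\xi'|)\le2$. Evaluating the form at $(q,T_0)$ shows that $d\le\rho$. By the definition of $\sigma$,
$$\rho(w_n^{-1}\xi,w_n^{-1}\xi')\le R_n\,\rho(\xi,\xi'),\qquad
R_n=\frac{\kappa(w_n)}{\alpha(w_nT_0,\xi)\,\alpha(w_nT_0,\xi')}.$$
Each angle here is at least $1/(\Lambda(w_n)\Lambda(w_n^{-1}))$. As $S$ is finite, there is $b>0$ with $R_n\le e^{bn}$ for all $n\ge1$. By (7.2) and Lemma~7.1, we have $R_n\le e^{-cn/2}$ with probability at least $1-\eps_n$, where $\eps_n\to0$ does not depend on $\xi,\xi'$.

Fix $n$ with $\eps_nb<(1-\eps_n)c/2$. For small $s\in(0,1)$,
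$$\EE R_n^s\le(1-\eps_n)e^{-scn/2}+\eps_ne^{sbn}<1,$$
because the middle expression equals $1$ and has negative derivative at $s=0$. Iterating over independent blocks of length $n$, we see that the mean of $\rho^s$ decays exponentially, uniformly in $\xi,\xi'$. It remains to note that $d\le2\rho^s$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
For $g\in S$ and $|\xi|=1$, put $h_g(\xi)=\log|g^{-1}\xi|=\log\ip{gT_0}\xi$. This is a Lipschitz function on $\CC$, since $gT_0\in\QQ$ and $\ip{gT_0}\xi$ is bounded away from zero. Fix $\xi\in\CC$. For $z\in\mathbb C^S$ with $\sum z_g=1$, consider the polynomials
$$\lambda_n(z)=\sum_{g_1,\dots,g_n,g\in S}z_{g_1}\cdots z_{g_n}z_g\;h_g(w_n^{-1}\xi).$$
Since $\sum z_g=1$,
$$\lambda_{n+1}(z)-\lambda_n(z)=\sum_{g_0,g_1,\dots,g_n,g\in S}z_{g_0}z_{g_1}\cdots z_{g_n}z_g\,\big(h_g(w_n^{-1}g_0^{-1}\xi)-h_g(w_n^{-1}\xi)\big).$$

Choose $t>1$ with $t\gamma<1$. On the neighbourhood $\{|z_g|<t\mu(g)\text{ for all }g\}$ of $\mu$, Lemma~8.1 bounds this difference by a constant times $(t\gamma)^n$. So $\lambda_n$ converges there uniformly to a holomorphic function.

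Let $z$ be a probability vector with support $S$ in this neighbourhood. For the $z$-walk,
$$\frac1n\sum_{k<n}\lambda_k(z)=\frac1n\,\EE\log|w_n^{-1}\xi|.$$
By Lemma~7.1, $\frac1n\log|w_n^{-1}\xi|\to\lambda(z)$ a.s., and these variables are uniformly bounded. Hence the holomorphic limit equals $\lambda(z)$.
\end{proof}

\section{Dependent increments}

For an operator on a Banach space, let $\chi$ denote the infimum of the radii $r$ such that finitely many balls of radius $r$ cover the image of the unit ball. We use the following form of the multiplicative ergodic theorem; see~\cite{Bl}.

Let $(A_n)$ be a stationary ergodic sequence of bounded operators taking countably many values, with $\EE\log^+\|A_1\|<\infty$. Put $l=\lim\frac1n\log\chi(A_n\cdots A_1)$. Then there is a nonrandom set of exponents greater than $l$, with finitely many members above any $l'>l$, for which the following holds a.s. For every vector $y$, the sequence $\frac1n\log\|A_n\cdots A_1y\|$ either converges to one of these exponents or has upper limit at most $l$.

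\begin{proof}[Proof of Theorem 5]
Let $A(g)$ be the operator on $\QQ^*$ adjoint to $q\mapsto gq$. Its norm is at most $C\Lambda(g)$, and $A(g_n)\cdots A(g_1)=A(w_n)$. Moreover,
$$\|A(w_n)\eta_u\|_*=\ell(w_n^{-1}u)\ge1 .$$
It therefore suffices to show that $\chi(A(g))$ is bounded on $G$, for then $l\le0$.

Given $g$, take $L\ge4C\Lambda(g)$. Let $W$ be the subspace of those $q\in\QQ$ with $q_v=0$ for all $|v|=L$. It has finite codimension. By (3.2), $|q|_0\le4\|q\|/L$ on $W$, so by (3.3), $\|gq\|\le10\|q\|$ on $W$. By the Hahn--Banach theorem, the image of the unit ball under $A(g)$ lies within distance $10$ of the annihilator of $W$. This image is bounded and the annihilator is finite-dimensional, so $\chi(A(g))\le10$.
\end{proof}

\end{document}
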